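\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\proofend}{\hfill$\Box$\medskip}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{V^\natural}
\newcommand{\Gr}{\mathcal{B}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Fi}{\mathrm{Fi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Order of the Automorphism Group of a\\ Vertex Operator Algebra of Moonshine Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

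\begin{document}
\maketitle

\begin{abstract}
H\"ohn and Seysen computed the order of the automorphism group of the Moonshine module from its explicit construction. We extend their theorem to vertex operator algebras for which no construction is given.
Let $V$ be a unitary, strongly rational, holomorphic vertex operator algebra of central charge $24$ with $V_1=0$. If $V$ has more than $60$ automorphisms, then $V$ is the Moonshine module, so that $\Aut(V)$ is the Monster. A single automorphism of type 3A already suffices.
The proof uses reflections in abelian orbifolds and a reconstruction of the $306936$ axes of the Conway--Parker algebra.
We also prove a conjecture of Carnahan, Komuro and Urano on trace functions. The uniqueness conjecture of Frenkel, Lepowsky and Meurman remains open when the automorphism group has one of ten small orders.
\end{abstract}

\section{Introduction}

We say that a vertex operator algebra $V$ is of {\em Moonshine type} if it is unitary, strongly rational and holomorphic of central charge $24$, and $V_1=0$. We will prove that for such a $V$, either
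$$|\Aut(V)|\in\{1,\,2,\,4,\,6,\,8,\,10,\,16,\,20,\,24,\,60\},$$
or $V$ is isomorphic to the Moonshine module $\V$ and
$$|\Aut(V)|=2^{46}\cdot3^{20}\cdot5^9\cdot7^6\cdot11^2\cdot13^3\cdot17\cdot19\cdot23\cdot29\cdot31\cdot41\cdot47\cdot59\cdot71.$$

The Monster $\M$ was constructed by Griess~\cite{Gr}, and $\V$ by Frenkel, Lepowsky and Meurman~\cite{FLM}. The order of $\M$ was established in~\cite{GMS}, and Tits~\cite{Ti} identified $\M$ as the full automorphism group of the Griess algebra. Carnahan~\cite{Ca} obtained $|\Aut(\V)|$ up to a power of $11$ by orbifold methods. H\"ohn and Seysen~\cite{HS} gave a self-contained computation of $|\M|$ and a new proof of $\M=\Aut(\V)$. They start from a visible group $2^{1+24}_+.\mathrm{Co}_1$ and a triality automorphism. We replace this hypothesis by the assumption that there are more than $60$ automorphisms of any kind. The numerical value of $|\Aut(\V)|$ is taken from their paper.

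It is conjectured in~\cite{FLM} that $\V$ is the only example. The conclusion $V\cong\V$ is known, without unitarity, if $V_2$ is the Griess algebra~\cite{DGL}, if $V$ is framed~\cite{LY}, if $V$ contains two orthogonal Ising vectors~\cite{ALY}, or if $V$ has a non-Fricke automorphism~\cite{CKU}. A recent approach through partition functions depends on two open conjectures~\cite{CC}. These results leave open, for instance, a second example with an automorphism of order $71$.

We do not prove the uniqueness conjecture. It predicts that our first alternative never occurs. Our methods need an automorphism to start from, and they do not settle the case of a single involution.

\paragraph{A strategy for bounding the order.}
Suppose that $V\not\cong\V$. By~\cite{CKU}, the twisted modules of $V$ then contain vectors of weight less than one. After adjoining a free boson, such a vector generates a copy of $\mathfrak{sl}_2$, whose Weyl reflection acts on the fixed-point subalgebra. This construction is due to Volpato~\cite{Vo}, following~\cite{PPV} and a conjecture in~\cite{HKO}. We play several of these reflections against each other. Their products are new automorphisms of $V$, and they severely restrict the centralizers in $\Aut(V)$.

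An automorphism of type 3A needs a different idea. It determines a $783$-dimensional algebra $X$ inside $V_2$. For $\V$ this is the Conway--Parker algebra of $3.\Fi_{24}$, see~\cite{No,Ho2}, which has $306936$ distinguished vectors called {\em axes}. This number equals $\dim S^2X$, and the axes can be recovered from the joint eigenvectors of certain operators on $S^2X$. The identities behind this involve such small diagrams that they hold for every $V$. Each axis gives an Ising vector, and we obtain more commuting involutions than the reflections allow. The reduction of diagrams is in the spirit of~\cite{Ku}, and the recovery of points from commuting operators follows the flat extension method for moment problems~\cite{CF}.

\paragraph{Outline.}
Section~2 collects the results we quote. Section~3 introduces the reflections and applies them to $2$-subgroups and to elements of odd prime order. Section~4 treats type 3A. In Section~5 we determine the possible orders and prove the conjecture of~\cite{CKU}.

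\section{Vertex operator algebras of Moonshine type}

In this section, we fix notation and recall known facts. Throughout, $V$ is of Moonshine type and $G=\Aut(V)$. We call $V$ {\em exotic} if $V\not\cong\V$.

\subsection{The Griess algebra}

The space $\Gr=V_2$ carries the commutative product $ab=a_{(1)}b$ and the invariant form $(a|b)\mathbf 1=a_{(3)}b$. Write $R_a$ for multiplication by $a$, and $\bar a$ for the image of $a$ under the antilinear involution $\theta$ of the unitary structure. The form $\ip ab=(a|\bar b)$ is positive definite. Vectors fixed by $\theta$ are called {\em real}. Real vectors satisfy Norton's inequality~\cite{Mi}
\begin{equation}\label{norton}
(aa|bb)\ge(ab|ab).
\end{equation}
A vector $e\ne0$ with $ee=2e$ is a Virasoro vector of central charge $2(e|e)$, see~\cite{Mi}. If $e$ is real, this central charge is at least $\frac12$ by~\cite{FQS}, and equality means that $e$ is an Ising vector.

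\begin{Lemma}\label{max}
If $e$ is real, $(e|e)=\frac14$ and $(e|ee)\ge\frac12$, then $e$ is an Ising vector.
\end{Lemma}

\pf Let $\lambda>0$ be the maximum of $(v|vv)$ on the real unit sphere. A maximizer satisfies $vv=\lambda v$, so $2v/\lambda$ has central charge $8/\lambda^2$. Hence $\lambda\le4$. Thus $2e$ is a maximizer, $\lambda=4$, and $ee=2e$. \proofend

The space $\Gr$ is a conformal $11$-design~\cite{Ho1}, so the Matsuo--Norton trace formulae~\cite{Ma,Ya} hold. We need only their shape.

\begin{Theorem}\label{traces}
For $m\le5$, the trace of $R_{a_1}\cdots R_{a_m}$ on $\Gr$ is a linear combination, with coefficients independent of $V$, of expressions built from the $a_i$ and the conformal vector $\omega$ by the product and the form, together with an alternating form in the $a_i$ if $m=5$.
\end{Theorem}

\subsection{Automorphisms}

For $g\in G$ of finite order, let $T_g$ be its graded trace and $V(g)$ the unique irreducible $g$-twisted module.

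\begin{Theorem}[\cite{Bo,DLM,EMS,CKU}; see also \cite{Ca}, Theorem~5.3]\label{cku}
The function $T_g$ is the McKay--Thompson series of an element of $\M$ or one of the functions {\rm 9a, 63a, 117a}. Its $k$-th replicate is $T_{g^k}$, and $V(g)$ has character $T_g(-1/\tau)$. If some $T_g$ is a non-Fricke monstrous function, then $V\cong\V$. Unitarity is not needed here.
\end{Theorem}

We name the {\em type} of $g$ after the corresponding class of $\M$. The tables in~\cite{CN} give the following for exotic $V$.
\begin{itemize}[itemsep=0pt]
\item An element of prime order $p$ has type $p$A (the group $\Gamma_0(p)+$) or 3C, and $p$ divides $|\M|$.
\item An element of order $4$ has type 4B, and there is no element of order $16$.
\item The square of an element of order $6$ has type 3A.
\end{itemize}
For the types $p$A, 3C and 4B one has
\begin{equation}\label{level}
T_g(-1/\tau)=q^{-1/k}+O(q^{1/k})
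\end{equation}
with $k=p$, $9$ and $8$, respectively. We call $k$ the {\em level} of $g$. Equation~\eqref{level} says that the weight $1-1/k$ occurs in $V(g)$ with multiplicity one and that all other weights exceed $1$.

\begin{Lemma}
The group $G$ is finite and commutes with $\theta$.
\end{Lemma}

\pf By~\cite{DG}, $G$ is a linear algebraic group. It is closed under the adjoint $g^*=\theta g^{-1}\theta$, hence reductive. If it were infinite, it would contain a torus and thus an element of order $73$, contrary to Theorem~\ref{cku}. Now $g^*g$ is a positive operator of finite order, so $g^*g=1$. \proofend

The Miyamoto map $e\mapsto\tau_e$ is a bijection from the Ising vectors to the involutions of type 2A. This is a case of the correspondence in~\cite{HM}; the proof in \cite{HS}, Theorem~2.13, uses only the character of $\V$. In particular, all Ising vectors are real.

\begin{Theorem}[Sakuma~\cite{Sa}]\label{sakuma}
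For distinct Ising vectors $e$ and $f$, the pair formed by the order of $\tau_e\tau_f$ and the number $1024\,(e|f)$ is one of
$$(2,32),\ (2,0),\ (3,13),\ (3,4),\ (4,8),\ (4,4),\ (5,6),\ (6,5).$$
\end{Theorem}

Thus, for exotic $V$, a product of two involutions has order at most $6$.

\section{Reflections in abelian orbifolds}

In this section, we will prove the following two results.

\begin{Proposition}\label{two}
If $V$ is exotic, then $G$ has no subgroup $\Z_2^3$ or $\Z_4\times\Z_2$, and a Sylow $2$-subgroup has order at most $16$.
\end{Proposition}

\begin{Proposition}\label{odd}
Let $V$ be exotic and let $g\in G$ have odd prime order $p$. Let $H$ be the set of all $h\in N_G(\langle g\rangle)$ with $[h,C_G(g)]\subseteq\langle g\rangle$.
\begin{enumerate}[label={\rm(\alph*)},itemsep=0pt]
\item If $p\ge5$, some $h\in H$ induces an automorphism of order $(p-1)/2$ on $\langle g\rangle$.
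\item If $p\equiv1\pmod4$ or $g$ has type {\rm 3C}, some involution in $H$ inverts $g$.
\item If $p=7$, then $G$ contains an element of type {\rm 3A}.
\end{enumerate}
\end{Proposition}

\subsection{Roots and reflections}\label{roots}

This subsection does not use unitarity. Let $A\le G$ be a finite abelian group whose non-identity elements all satisfy~\eqref{level} for some integer $k\ge2$. The algebra $W=V^A$ is strongly rational~\cite{CM}. The projective action of $A$ on $V(a)$ can be linearized, since the lowest weight space is one-dimensional. By~\cite{DRX}, each $V(a)$ therefore splits into $|A|$ irreducible $W$-modules of quantum dimension one, and every irreducible $W$-module arises in this way.

The irreducible modules $W^y$ are thus indexed by an abelian group $D$ of order $|A|^2$. Their weights modulo $\Z$ define a nondegenerate quadratic form $Q\colon D\to\Q/\Z$, with bilinear form $B$. Isotropic subgroups give simple current extensions, which are unique up to isomorphism~\cite{EMS}.

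Let $\pi\colon D\to A$ be the homomorphism with $W^y\subset V(\pi y)$. Its kernel indexes the summands of $V$ and is isotropic. For $\chi\in\ker\pi$ we may therefore write $\chi(\pi y)=B(\chi,y)$; this identifies $\ker\pi$ with the dual of $A$. An automorphism of $W$ that preserves $\ker\pi$ lifts to an element of $N_G(A)$, uniquely up to $A$, see~\cite{Sh}.

For $a\ne1$ of level $k$, exactly one $x\in\pi^{-1}(a)$ gives a module of lowest weight less than $1$. We call $x$ the {\em root} over $a$, of level $k$. It satisfies $Q(x)=-1/k$, and $-x$ is the root over $a^{-1}$. Automorphisms of $W$ permute the roots.

\begin{Lemma}\label{refl}
Let $x$ be a root of level $k$.
\begin{enumerate}[label={\rm(\alph*)},itemsep=0pt]
\item We have $kx=0$, and $2x$ is not a root of level $k/4$.
\item There is an $s_x\in\Aut(W)$ with $s_x^2=1$ and $\varphi s_x\varphi^{-1}=s_{\varphi(x)}$ for all $\varphi\in\Aut(W)$.
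\item The automorphism $s_x$ acts on $D$ by $y\mapsto y+kB(x,y)\,x$.
\end{enumerate}
\end{Lemma}

\pf Take a vector $\beta$ with $(\beta,\beta)=2/k$, and let $n$ be the least common multiple of $k$ and the order of $x$. Write $M(\mu)$ for the Fock module of charge $\mu$. Then
$$U=\bigoplus_{j\in\Z}W^{jx}\otimes M(j\beta)$$
is a simple current extension of $W\otimes V_{n\Z\beta}$, and it is strongly rational. The Lie algebra $U_1$ is reductive~\cite{DM1}. Since $W_1=0$, it has the Cartan subalgebra $\C\beta$, and $\pm\beta$ are among its roots. Hence $U_1\cong\mathfrak{sl}_2$, with coroot $k\beta$ and level $k$. If $2x$ were a root of level $k/4$, then $2\beta$ would be a root of $U_1$, which is impossible.

A Weyl element $w\in\mathrm{SL}_2(\C)$ preserves the commutant $W$ of the Heisenberg subalgebra. Let $s_x$ be its restriction to $W$. The torus acts trivially on $W$, so $s_x$ does not depend on $w$, and $s_x^2=1$. By uniqueness of simple current extensions, $\varphi$ extends to an isomorphism between the algebras $U$ attached to $x$ and $\varphi(x)$. This gives~(b).

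For $y\in D$, choose $\mu\in\Q\beta$ with $(\mu,\beta)\equiv-B(x,y)$ modulo $\Z$. Then $\bigoplus_jW^{y+jx}\otimes M(\mu+j\beta)$ is a $U$-module. Its weight spaces are finite-dimensional $\mathfrak{sl}_2$-modules, so $m=k(\mu,\beta)$ is an integer. Thus $kB(x,y)=0$ in $\Q/\Z$ for all $y$, and $kx=0$. Finally, $w$ carries the summand of charge $\mu$ to that of charge $-\mu=\mu-m\beta$. So $s_x$ maps $y$ to $y-mx$. \proofend

\subsection{Subgroups of $2$-power order}

\noindent{\bf Proof of Proposition~\ref{two}:}
Let $A$ be $\Z_2^3$ or $\Z_4\times\Z_2$. Let $z_1,z_2,z_3$ be the roots over the involutions of a four-subgroup. They satisfy $2z_i=0$ and $Q(z_i)=\frac12$. Their sum lies in $\ker\pi$, so
$$0=\tfrac32+\sum_{i<j}B(z_i,z_j).$$
Hence $B(z_i,z_j)=\frac12$ for some $i<j$. Then $s_{z_i}(z_j)=z_i+z_j$ is a root, necessarily the third one. It follows that
\begin{equation}\label{fermions}
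z_1+z_2+z_3=0,\qquad B(z_i,z_j)=\tfrac12\quad\text{for all }i\ne j.
\end{equation}

Suppose that $A=\Z_2^3$, and let $z$ be a root over an involution outside our four-subgroup. By~\eqref{fermions} for the other four-subgroups, $B(z,z_i)=\frac12$ for all three $i$. This contradicts $z_1+z_2+z_3=0$.

Suppose that $A=\langle a\rangle\times\langle t\rangle$ with $a$ of order $4$. Let $z_1,z_2,z_3$ lie over $a^2$, $t$, $a^2t$. We claim that every root $x$ of level $8$ is orthogonal to all $z_i$. If $B(x,z_1)=\frac12$, then $x+z_1$ is the root over $\pi(x)^{-1}$, so $x+z_1=-x$. If $B(x,z_1)=0$ and $B(x,z_2)=B(x,z_3)=\frac12$, then $x+z_2$ and $x+z_3$ are roots over mutually inverse elements, so their sum is zero. In both cases $2x=z_1$, contrary to Lemma~\ref{refl}(a). This proves the claim.

Let $x$ and $x'$ be the roots over $a$ and $at$, and put $\chi=x'-x-z_2\in\ker\pi$. Then $\chi(a^2)=B(\chi,z_1)=\frac12$. On the other hand, $Q(x')=Q(x)+\frac12+\chi(at)$ gives $\chi(at)=\frac12$, and so $\chi(a^2)=2\chi(at)=0$. This is a contradiction.

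Hence every four-subgroup of a Sylow $2$-subgroup $S$ is self-centralizing in $S$. So $S$ is cyclic, dihedral, semidihedral or generalized quaternion (\cite{Hu}, III.8.2, III.11.9, III.14.23). It has a cyclic subgroup of index at most $2$ and no element of order $16$. \proofend

\subsection{Elements of odd prime order}

\noindent{\bf Proof of Proposition~\ref{odd}:}
Take $A=\langle g\rangle$. The group $C_G(g)$ fixes every root, so it commutes on $W$ with every $s_x$. Hence any lift of a product of reflections lies in $H$.

If $g$ has type 3C, a root $x$ has $B(x,x)=-\frac29$ and therefore generates $D$. So $s_x$ acts as $-1$ and lifts to an element $h$ inverting $g$. Since $h^2$ lies in $\langle g\rangle$ and commutes with $h$, we have $h^2=1$.

Let $g$ have type $p$A. By~\cite{EMS}, we may take $D=\Z_p^2$ with $Q(i,j)=ij/p$ and $\pi(i,j)=g^i$. The roots are $x_a=(a,-a^{-1})$ for $a\in\Z_p^\times$, and Lemma~\ref{refl}(c) gives
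$$s_{x_a}(i,j)=(a^2j,\,a^{-2}i).$$
Thus $\varphi_a=s_{x_a}s_{x_1}$ acts by $(i,j)\mapsto(a^2i,a^{-2}j)$. It lifts to an element $h\in H$ raising $g$ to the power $a^{\pm2}$. A primitive root $a$ gives~(a). If $a^2=-1$, then $s_{x_1}$ fixes $x_a$, so the two reflections commute. Then $\varphi_a^2=1$, and $h^2=1$ as before. This proves~(b).

Now let $p=7$. We have $x_1+x_2=x_3$ and $B(x_1,x_2)=\frac17$. Let $\Gamma=\Z\beta_1+\Z\beta_2$ with $(\beta_i,\beta_i)=\frac27$ and $(\beta_1,\beta_2)=-\frac17$, and define $f\colon\Gamma\to D$ by $f(\beta_i)=x_i$. The kernel of $f$ is $7\Gamma$, and
$$U=\bigoplus_{\lambda\in\Gamma}W^{f(\lambda)}\otimes M(\lambda)$$
is a simple current extension of $W\otimes V_{7\Gamma}$. The only nonzero charges in $U_1$ are the six shortest vectors of $\Gamma$, so $U_1\cong\mathfrak{sl}_3$ at level $7$. A cyclic permutation matrix $w\in\mathrm{SL}_3(\C)$ acts on $W\otimes M(0)$ as $\varphi_2\otimes\nu$, where $\nu$ is a rotation of order $3$.

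Both $w$ and $w^{-1}$ are conjugate to $\exp(2\pi iv)$ with $v=\mathrm{diag}(\frac13,0,-\frac13)$. Shifting $U$ by $v$ as in~\cite{Li} replaces $L_0$ by $L_0+v_{(0)}+\frac79$. So there is a $w$-twisted module with weights in $\frac19+\frac13\Z$. As a module for $W\otimes M(0)$, it is the tensor product of a $\varphi_2$-twisted $W$-module and the $\nu$-twisted Fock space. The latter has weights in $\frac19+\frac13\Z$, so the former has weights in $\frac13\Z$.

As $\varphi_2$ fixes only $0\in D$, there is just one irreducible $\varphi_2$-twisted $W$-module (\cite{DLM}, Theorem~10.2). Its weights therefore lie in $\frac13\Z$. A lift $h$ of $\varphi_2$ has order $3$, since $h^3\in\langle g\rangle$ commutes with $h$. The irreducible twisted module is a subquotient of $V(h)$. For type 3C the weights of $V(h)$ would lie in $\frac89+\frac13\Z$, so $h$ has type 3A. \proofend

\section{Counting the axes in the Conway--Parker algebra}

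A {\em Potts subalgebra} of $V$ is a $\theta$-stable subalgebra $K\cong L(\frac45,0)\oplus L(\frac45,3)$. The aim of this section is the following result.

\begin{Proposition}\label{potts}
If $V$ has an automorphism of type {\rm 3A}, or more generally a Potts subalgebra, then $V\cong\V$.
\end{Proposition}

Let us first see that an element $g$ of type 3A gives a Potts subalgebra; compare~\cite{Vo}. In the proof of Lemma~\ref{refl} for $A=\langle g\rangle$, the space $U_1$ generates the simple affine algebra of $\mathfrak{sl}_2$ at level $3$, see~\cite{DM2}. Its intersection $K$ with $W$ is the parafermion algebra, which is $L(\frac45,0)\oplus L(\frac45,3)$ by~\cite{DLY}. Since $\theta$ commutes with $g$, it preserves $W$ and the pair of roots. It thus extends to an antilinear automorphism of $U$ and preserves $K$.

\subsection{The algebra $X$}

Fix a Potts subalgebra $K$ with conformal vector $u$. It is rational with six irreducible modules, of lowest weights $0,\frac25,\frac23,\frac23,\frac1{15},\frac1{15}$; see~\cite{HLY}. The two modules $P^\pm$ of weight $\frac23$ are mutually dual simple currents of order $3$. Since $V_1=0$, the space $\Gr$ is spanned by $u$ and by lowest weight vectors of $K$-submodules.

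Let $X\subset\Gr$ be the part of type $P^+$, so that $\bar X$ is the part of type $P^-$. Put $\Gr_0=\ker R_u$. The fusion rules give
$$XX\subset\bar X,\qquad X\bar X\subset\C u\oplus\Gr_0,\qquad \Gr_0X\subset X.$$
Define a conjugate-bilinear product on $X$ by
$$a*b=\tfrac32\,\overline{ab}.$$
The trilinear form $\ip a{b*c}$ is symmetric.

\begin{Lemma}\label{tree}
For $a,b,c\in X$ we have
$$(a\bar b)\,c=\tfrac13\,b*(a*c)+\tfrac{11}9\ip ab\,c+\tfrac13\ip cb\,a.$$
\end{Lemma}

\pf Let $d\in X$ and $s=1-z$. The function $\Phi(z)=(\bar d\,|\,Y(\bar b,1)Y(a,z)c)$ is rational, with poles only at $0$ and $1$. Put $\alpha=\ip ab\ip cd$ and $\alpha'=\ip ad\ip cb$. Since $V_1=0$, the expansions of $\Phi$ at $z=0$, $1$ and $\infty$ begin with
$$(ac|\bar b\bar d)\,z^{-2},\qquad \alpha s^{-4}+0\cdot s^{-3}+(a\bar b|c\bar d)\,s^{-2},\qquad \alpha'+0\cdot z^{-1}.$$

The relevant fusion rules of $K$ have multiplicity one. So the series $\Phi$ is the product of a series coming from the multiplicity spaces and the parafermion four-point function
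$$f(z)=z^{-2/3}s^{-4/3}h(s),\qquad h(s)=1-\tfrac23s+s^2.$$
(This is the four-point function $s^{-2}h(s)$ of the level $3$ currents, divided by the free boson factor $z^{2/3}s^{-2/3}$.) Replacing $a$ by $u_{(0)}a$ replaces $f$ by $f'$. Hence $\Phi f'/f$ also has poles only at $0$ and $1$, and $\Phi$ vanishes at both zeros of $h$.

Therefore $z^2s^4\Phi/h$ is a polynomial in $s$ of degree at most $4$. We have $z^2/h=1-\frac43s-\frac89s^2+\cdots$ at $s=0$ and $z^2/h=1-\frac43s^{-1}+\cdots$ at $s=\infty$. So this polynomial equals
$$\alpha\left(1-\tfrac43s-\tfrac89s^2\right)+(a\bar b|c\bar d)\,s^2+\alpha'\left(s^4-\tfrac43s^3\right).$$
Setting $s=1$ gives $\frac34(ac|\bar b\bar d)=(a\bar b|c\bar d)-\frac{11}9\alpha-\frac13\alpha'$. The left side is $\frac13\ip{b*(a*c)}d$. \proofend

\begin{Lemma}\label{loops}
We have $\dim X=783$ and $\tr_XR_y=90\,(y|\omega)$ for $y\in\Gr_0$. The operators $S_{a,b}\colon c\mapsto b*(a*c)$ satisfy $\tr S_{a,b}=98\ip ab$, and $\tr(S_{a,b}S_{c,d})$ is a linear combination of
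$$\ip{b*d}{a*c},\qquad \ip ab\ip cd,\qquad \ip ad\ip cb$$
with coefficients independent of $V$ and $K$.
\end{Lemma}

\pf On $u^\perp$, the projection onto $X\oplus\bar X$ is a cubic polynomial in $R_u$. Let $y,y'\in\Gr_0$. We have $uy=uy'=0$, and traces of words in $R_y,R_{y'}$ of length at most two agree on the dual spaces $X$ and $\bar X$. Apply Theorem~\ref{traces} to $R_u^j$, $R_u^jR_y$ and $R_u^jR_yR_{y'}$ for $j\le3$. We find that $\dim X$ is a constant, that $\tr_XR_y$ is a constant multiple of $(y|\omega)$, and that $\tr_XR_yR_{y'}$ is a fixed combination of $(y|y')$ and $(y|\omega)(y'|\omega)$. The dimension is $783$, as it is in $\V$ (see~\cite{Ma,HLY}). Taking $y=\omega-u$ gives the constant $90$.

Now $a\bar b=\frac53\ip ab\,u+y$ with $y\in\Gr_0$ and $(y|\omega)=\frac43\ip ab$. Hence $\tr_XR_{a\bar b}=990\ip ab$. Lemma~\ref{tree} expresses $S_{a,b}$ through $R_{a\bar b}$ and gives $\tr S_{a,b}=(2970-2871-1)\ip ab$. In the same way, $\tr(S_{a,b}S_{c,d})$ is a fixed combination of $(a\bar b|c\bar d)$, $\ip ab\ip cd$ and $\ip ad\ip cb$. A second use of Lemma~\ref{tree} completes the proof. \proofend

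A {\em diagram} is a bipartite trivalent graph, possibly with free legs, multiple edges and components without vertices. It defines a tensor on $X$: place the form $\ip a{b*c}$ at the vertices of one colour and its complex conjugate at the others, and contract along the edges. By Lemma~\ref{loops}, a diagram containing a cycle of length $2$ or $4$ equals a universal linear combination of diagrams with fewer vertices.

\begin{Lemma}\label{transfer}
Consider a linear relation between diagrams with at most six vertices each. If it holds for one pair $(V,K)$, then it holds for all pairs.
\end{Lemma}

\pf A bipartite trivalent graph without cycles of length $2$ or $4$ has at least $2+4+8=14$ vertices. By induction, the value of a closed diagram with at most $12$ vertices is independent of $(V,K)$. The squared norm of the relation is a combination of such values, and the norm is positive definite. \proofend

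\subsection{Axes and Ising vectors}

\begin{Definition}\rm
A vector $x\in X$ is an {\em axis} if $\ip xx=9$, $x*x=10x$, and
\begin{equation}\label{axis}
x*(x*v)=v+11\ip vx\,x\qquad\text{for all }v\in X.
\end{equation}
For an axis $x$, define $t_x\in\Gr_0$ and $e_x\in\Gr$ by
$$x\bar x=15u+28t_x,\qquad e_x=\tfrac1{32}\bigl(5u+14t_x+3(x+\bar x)\bigr).$$
\end{Definition}

Let $\zeta=e^{2\pi i/3}$. If $x$ is an axis, then so is $\zeta x$.

\begin{Lemma}\label{ising}
Let $x$ and $y$ be axes and $\alpha=\ip xy$. Then $e_x$ is an Ising vector, and
$$1024\,(e_x|e_y)=13+|\alpha|^2+18\re\alpha.$$
\end{Lemma}

\pf Lemma~\ref{tree} and~\eqref{axis} give $t_xv=\frac1{21}(v+3\ip vx\,x)$ for $v\in X$. Hence
$$(t_x|t_y)=\tfrac1{28}\ip{t_xy}y=\tfrac1{196}(3+|\alpha|^2).$$
With $(u|u)=\frac25$, the formula follows. In particular, $(e_x|e_x)=\frac14$.

Put $t=t_x$, so that $(u+t)x=2x$. Apply~\eqref{norton} to $u+t$ and the real and imaginary parts of $x$. This gives
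$$12+28\,(t|tt)=\bigl((u+t)(u+t)\,|\,x\bar x\bigr)\ge36,$$
that is, $(t|tt)\ge\frac67$. Using $(5u+14t|x\bar x)=198$ and $(x|xx)=60$, we obtain
$$32^3(e_x|e_xe_x)=100+14^3(t|tt)+54\cdot198+54\cdot60\ge16384.$$
So $(e_x|e_xe_x)\ge\frac12$, and Lemma~\ref{max} applies. \proofend

\paragraph{The axes of the Moonshine module.}
We recall the following from~\cite{Atlas,SY,HLY}. Let $g\in\M$ have class 3A. Its normalizer $3.\Fi_{24}$ preserves a Potts subalgebra $K$, and $g$ acts on $X$ as a primitive cube root of unity. Each of the
$$N=306936$$
Fischer transpositions lifts to three 2A involutions. These generate a group $S_3$ containing $g$, with centralizer $\Fi_{23}$. Their Ising vectors generate a 3A-algebra containing $K$, whose weight two space has a basis $u,t,x,\bar x$ with $x\in X$, $t\in\Gr_0$ and
$$\ip xx=9,\qquad x*x=10x,\qquad x\bar x=15u+28t,\qquad tx=\tfrac43x.$$
The three Ising vectors are given by the formula for $e_x$, applied to $x$, $\zeta x$ and $\zeta^2x$. The involution $\tau=\tau_{e_x}$ fixes $u$ and $t$ and exchanges $X$ and $\bar X$.

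Choose one such $x$ for each transposition, and call these vectors $x_1,\dots,x_N$. For $b,c,v\in X$ put
\begin{align*}
12\,\Delta(v;b,c)={}&(v*b)*(v*c)-\tfrac1{10}(v*v)*(b*c)+\ip v{b*c}\,v\\
&-\tfrac1{10}\ip b{v*v}\,c-\tfrac1{10}\ip c{v*v}\,b.
\end{align*}
This is quadratic in $v$ and linear in $b$ and $c$. It is a combination of diagrams with at most three vertices, and it makes sense for every $(V,K)$.

\begin{Lemma}\label{moon}
In $\V$, each $x_i$ is an axis, and $\Delta(x_i;b,c)=\ip b{x_i}\ip c{x_i}\,x_i$. For $i\ne j$, the number $\ip{x_i}{x_j}$ is $0$ or a cube root of unity.
\end{Lemma}

\pf Let $x=x_i$. The group $\Fi_{23}$ acts nontrivially on $X\cap x^\perp$. It acts irreducibly, because $782$ is its smallest nontrivial degree. So $t$ acts on this space as a scalar. Since $\tr_XR_t=90\cdot\frac37$, that scalar is $\frac1{21}$.

For $v\in X\cap x^\perp$ we have $e_x(v-\tau v)=\frac1{16}(v-\tau v)$. The $\bar X$-component reads $\frac3{32}xv-\frac18\tau v=-\frac1{16}\tau v$, so $xv=\frac23\tau v$. Put $\sigma v=\overline{\tau v}$. This is an antiunitary involution of $X$ which preserves $*$ and fixes $x$. We have shown that
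$$x*v=\sigma v+\ip xv\,x\qquad\text{for all }v\in X.$$
This implies~\eqref{axis} and $x*\sigma v=v+\ip vx\,x$. Expanding with $\sigma b*\sigma c=\sigma(b*c)$ gives
$$(x*b)*(x*c)=x*(b*c)-\ip x{b*c}\,x+\ip bx\,c+\ip cx\,b+12\ip bx\ip cx\,x.$$
Since $x=\frac1{10}x*x$, this is the formula for $\Delta$.

Let $\alpha=\ip{x_i}{x_j}$. By Lemma~\ref{ising}, the three numbers $1024\,(e_{x_i}|e_{\zeta^kx_j})$ have mean $13+|\alpha|^2$. We apply Theorem~\ref{sakuma}. If the transpositions do not commute, the three products of Miyamoto involutions have order $3$. The numbers are then at most $13$, so $\alpha=0$. If the transpositions commute, the products have orders $2,6,6$. The numbers must then be $32,5,5$, so $|\alpha|=1$ and $\zeta^k\alpha=1$ for some $k$. \proofend

\subsection{Recovering the axes}

Let $(V,K)$ be arbitrary. The space $P=S^2X$ has dimension $783\cdot784/2=N$. Write $a\circ b=\frac12(a\otimes b+b\otimes a)$, and put $p(v)=\ip p{v\circ v}$ for $p\in P$ and $v\in X$.

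Let $m\colon P\to X$ be the conjugate-linear map with $m(a\circ b)=a*b$. Define $\Pi$ by $\ip{\Pi p}q=\ip{mq}{mp}$. Lemma~\ref{loops} gives $\Pi^2=98\,\Pi$. So $T=72+36\,\Pi$ is positive definite, with inverse $\frac1{72}(1-\frac1{100}\Pi)$. For axes $x$ and $y$ we get
\begin{equation}\label{orth}
\ip{T^{-1}(x\circ x)}{y\circ y}=\tfrac1{72}\bigl(\ip xy^2-\ip yx\bigr).
\end{equation}
We give $P$ the scalar product $[p,q]=\ip{Tp}q$. For $a\in X$, define a conjugate-linear operator $F_a$ on $P$ by
$$\bigl(F_a(b\circ c)\bigr)(v)=\ip a{\Delta(v;b,c)}.$$
Finally, fix an orthonormal basis $(n_i)$ of $X$. For $v,w\in X$, define numbers $\lambda_{ij}=\lambda_{ij}(v,w)$ by requiring, for all $x\in X$,
\begin{equation}\label{lam}
\sum_{i,j}\lambda_{ij}\ip{n_i}x\ip x{n_j}=\ip{x*(x*v)}w-\tfrac19\ip xx\ip vw-11\ip vx\ip xw.
\end{equation}

\begin{Lemma}\label{ident}
The following hold for every $(V,K)$.
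\begin{enumerate}[label={\rm(\roman*)},itemsep=0pt]
\item $[F_ap,q]=[F_aq,p]$.
\item $[F_a(p_1\circ p_2),F_bq]$ is symmetric in $b,p_1,p_2$.
\item $\sum_iF_{n_i}F_{n_i}=9$.
\item $\sum_{i,j}\lambda_{ij}F_{n_i}(n_j\circ c)=0$ for all $v,w,c\in X$.
\end{enumerate}
\end{Lemma}

\pf First take $V=\V$. By~\eqref{orth} and Lemma~\ref{moon}, the $N$ vectors $x_i\circ x_i$ form an orthonormal basis of $P$ for the form $\ip{T^{-1}\cdot}{\cdot}$. Hence
$$[p,q]=\sum_ip(x_i)\,\overline{q(x_i)}.$$
Lemma~\ref{moon} also gives $(F_ap)(x_i)=\ip a{x_i}\,\overline{p(x_i)}$. The four identities follow at once.

It remains to count vertices. The diagrams in $F_a$ have at most three, and those in $T$ and $\lambda_{ij}$ have at most two. So (i), (iii) and (iv) involve at most six vertices. The expression in (ii) is
$$72\ip{F_ap}{F_bq}+36\ip{mF_bq}{mF_ap}.$$
The first term involves at most six vertices. The tensor $mF_ap$ has four legs and involves at most four vertices. A diagram with four legs and four vertices contains a cycle, which has length $2$ or $4$. So $mF_ap$ reduces universally to diagrams with at most two vertices. Lemma~\ref{transfer} now applies to all four identities. \proofend

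\begin{Lemma}\label{count}
For every $(V,K)$, the algebra $X$ contains $N$ pairwise non-proportional axes whose mutual scalar products are $0$ or cube roots of unity.
\end{Lemma}

\pf Consider $\Psi=[F_aF_bF_cp,q]$ with $p=p_1\circ p_2$ and $q=q_1\circ q_2$. By~(i),
$$\Psi=[F_aq,F_bF_cp]=[F_cp,F_bF_aq]=[F_cF_bF_aq,p].$$
By (ii), the first expression is symmetric in $b,q_1,q_2$, and the second in $b,p_1,p_2$. So $\Psi$ is symmetric in all five vectors. In particular, we may exchange $p$ and $q$ in $[F_cF_bF_aq,p]$, and we conclude that
$$F_aF_bF_c=F_cF_bF_a.$$
The linear operators $L_{ab}=F_aF_b$ therefore commute and satisfy $L_{ab}L_{cd}=L_{cb}L_{ad}$. By (i), the adjoint of $L_{ab}$ is $L_{ba}$. So $P$ has a $[\,,]$-orthogonal basis of joint eigenvectors.

Let $\xi$ be one of them, with $L_{ab}\xi=\ell(a,b)\xi$. The Hermitian form $\ell$ satisfies $\ell(a,b)\ell(c,d)=\ell(c,b)\ell(a,d)$, and it has trace $9$ by~(iii). Hence $\ell(a,b)=\ip ax\ip xb$ for some $x\in X$ with $\ip xx=9$. By (i) and (ii),
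$$\ip ax\ip xb\,[\xi,q_1\circ q_2]=[F_a(q_1\circ q_2),F_b\xi]$$
is symmetric in $b,q_1,q_2$. This forces $[\xi,q_1\circ q_2]=\kappa\ip x{q_1}\ip x{q_2}$ for some $\kappa\ne0$, that is,
$$\xi=\kappa\,T^{-1}(x\circ x).$$
Thus the joint eigenspaces are one-dimensional, and we obtain $N$ distinct lines $\C x$.

We have $L_{bc}F_a\xi=F_aL_{cb}\xi=\ell(b,c)F_a\xi$. So $F_a\xi$ is a multiple of $\xi$. Since $F_aF_a\xi=|\ip ax|^2\xi$, this multiple is $\varepsilon\ip ax$ for a constant $\varepsilon$ of absolute value $1$. By~(i),
$$[F_a(b\circ c),\xi]=\varepsilon\kappa\ip ax\ip xb\ip xc.$$
Now (iv) shows that~\eqref{lam} vanishes at $x$ for all $v$ and $w$. This is~\eqref{axis}.

The conjugate-linear map $v\mapsto x*v$ commutes with its square. By~\eqref{axis}, the eigenspace of that square for the eigenvalue $100$ is $\C x$. So $x*x$ is a multiple of $x$, with a factor of absolute value $10$. After multiplying $x$ by a phase, $x*x=10x$, and $x$ is an axis.

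For two of these axes, orthogonality of the eigenvectors and~\eqref{orth} give $\ip xy^2=\overline{\ip xy}$. \proofend

\noindent{\bf Proof of Proposition~\ref{potts}:}
Write the Gram matrix of the $N$ axes as $9+E$. It is positive semidefinite, of rank at most $783$ and trace $9N$. So all eigenvalues of $E$ are at least $-9$, and the largest is at least $9N/783-9=3519$. Hence
$$\tr E^3-\tr E^2\ge3519^2\cdot3518-810\,N>0.$$
Here $\tr E^2$ counts the ordered pairs of distinct non-orthogonal axes. The number $\tr E^3$ is at most the number of ordered triples of distinct axes with $\ip xy\ip yz\ip zx=1$. So some pair $(x,y)$ lies in two such triples, with third members $z$ and $z'$.

After multiplying $y,z,z'$ by cube roots of unity, all scalar products between distinct members of either triple equal $1$. By Lemma~\ref{ising}, the corresponding Ising vectors have scalar products $\frac{32}{1024}$. By Theorem~\ref{sakuma}, the involutions belonging to each triple commute. The four involutions are distinct, so at most one of $\tau_{e_z}$ and $\tau_{e_{z'}}$ equals $\tau_{e_x}\tau_{e_y}$. Thus $G$ contains $\Z_2^3$, and $V\cong\V$ by Proposition~\ref{two}. \proofend

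\section{Properties of the automorphism group}

In this section, we combine the results of Sections~3 and~4.

\begin{Lemma}\label{cent}
Let $V$ be exotic, and let $g\in G$ have odd prime order $p$. Then $C_G(g)=\langle g\rangle$, and the pair $(p,|N_G(\langle g\rangle)|)$ is one of
$$(3,6),\quad(5,10),\quad(5,20),\quad(11,11\cdot5),\quad(23,23\cdot11),\quad(47,47\cdot23).$$
\end{Lemma}

\pf By Proposition~\ref{potts}, all elements of order $3$ have type 3C. So $G$ has no element of order $6$, and by Proposition~\ref{odd}(c) none of order $7$. If an involution inverts $g$, then $g$ is a product of two involutions and $p\le5$. By Proposition~\ref{odd}(b), we therefore have $p\in\{3,5\}$, or else $p\ge11$ and $p\equiv3\pmod4$.

Take $h$ from Proposition~\ref{odd}(b) in the first case and from~(a) in the second. The map $c\mapsto[c,h]$ is a homomorphism $C_G(g)\to\langle g\rangle$ which is bijective on $\langle g\rangle$. Hence $C_G(g)=\langle g\rangle\times Z$, where $h$ centralizes $Z$.

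Suppose that $Z$ contains an involution $t$, with $p$ as small as possible. For $p=3$ we get an element of order $6$. For $p=5$, the involutions $hg$ and $ht$ have a product of order $10$. For $p\ge11$, a power of $h$ has odd prime order less than $p$ and commutes with $t$. All three cases are impossible. So no involution commutes with an element of odd prime order.

Suppose next that $Z\ne1$, again with $p$ minimal, and let $y\in Z$ have prime order. Some power $h'$ of $h$ has prime order less than $p$. It commutes with $y$, so its order is odd, and $C_G(h')=\langle h'\rangle$ by minimality. This group contains both $h$ and $y$. Then $h\in\langle y\rangle$ centralizes $g$, a contradiction. Thus $C_G(g)=\langle g\rangle$.

It follows that $N_G(\langle g\rangle)/\langle g\rangle$ embeds in $\Z_p^\times$, which settles $p=3$ and $p=5$. For $p\ge11$ no involution inverts $g$, so this quotient has order $(p-1)/2$. That number is prime, because a power of $h$ of prime order is self-centralizing. Among the prime divisors $11,19,23,31,47,59,71$ of $|\M|$, this leaves $11,23,47$ and $59$. The last would give an element of order $29$, which we have excluded. \proofend

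\begin{Theorem}\label{main}
Let $V$ be a unitary, strongly rational, holomorphic vertex operator algebra of central charge $24$ with $V_1=0$. Then either
$$|\Aut(V)|\in\{1,\,2,\,4,\,6,\,8,\,10,\,16,\,20,\,24,\,60\},$$
or $V\cong\V$, and $\Aut(V)$ is the Monster, of order
$$808{,}017{,}424{,}794{,}512{,}875{,}886{,}459{,}904{,}961{,}710{,}757{,}005{,}754{,}368{,}000{,}000{,}000.$$
\end{Theorem}

\pf For $V\cong\V$ we quote \cite{HS}, Theorems~5.1 and~5.7. Let $V$ be exotic. By Lemma~\ref{cent}, the nontrivial Sylow subgroups for odd primes have prime order. If one of the primes $47,23,11,5,2$ divides $|G|$, then so do all later ones in this list. By Proposition~\ref{two}, the $\{2,3\}$-part $n$ of $|G|$ divides $48$. We now count Sylow subgroups.

Suppose that $23$ divides $|G|$. The number of Sylow $23$-subgroups is $5n$ or $47\cdot5n$. This forces $n\equiv14\pmod{23}$, which no divisor of $48$ satisfies.

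Suppose that $11$ divides $|G|$. The number of Sylow $11$-subgroups is the even number $n$, so $n=12$ and $|G|=660$. But then there are $110\not\equiv1\pmod3$ Sylow $3$-subgroups.

Hence $|G|=2^a3^b5^c$ with $a\le4$ and $b,c\le1$. If $b=1$, then $2^{a-1}5^c\equiv1\pmod3$, so $a+c$ is odd. If $c=1$, then $2^{a-1}3^b$ or $2^{a-2}3^b$ is an integer congruent to $1$ modulo $5$. For $(b,c)=(1,0)$, $(0,1)$ and $(1,1)$ we obtain the orders $6$ or $24$, $10$ or $20$, and $60$, respectively. For $(b,c)=(0,0)$ the order divides $16$. \proofend

Together with Lemma~\ref{cent}, this gives a criterion involving a single element.

\begin{Corollary}
If a vertex operator algebra of Moonshine type has an automorphism whose order is not $1,2,3,4,5$ or $8$, then it is isomorphic to $\V$.
\end{Corollary}

We finish by removing the three exceptional functions from Theorem~\ref{cku}, as conjectured in~\cite{CKU}. Here unitarity is not required.

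\begin{Theorem}
Let $V$ be a strongly rational holomorphic vertex operator algebra of central charge $24$ with $V_1=0$. The graded trace of every automorphism of finite order is the McKay--Thompson series of an element of the Monster.
\end{Theorem}

\pf The functions 63a and 117a have 9a as a replicate. So it suffices to exclude an element $g$ of order $9$ whose trace is the function 9a, given by $T_g(\tau)^3=T_{\rm 3A}(3\tau)+42$; see~\cite{CKU}. In that case $V\not\cong\V$, so $g^3$ has level $3$ or $9$. Moreover $T_g(-1/\tau)=T_g(\tau/27)$, so the generators of $A=\langle g\rangle$ have level $27$. Thus Section~\ref{roots} applies.

Let $x$ and $z$ be the roots over $g$ and $g^3$, and put $\chi=z-3x\in\ker\pi$. Then $Q(z)=-\frac13+\chi(g^3)$ lies in $\frac13\Z/\Z$. So $z$ has level $3$ and $\chi(g^3)=0$. Hence
$$B(3z,x)=9B(x,x)+\chi(g^3)=-\tfrac23\ne0.$$
This contradicts $3z=0$, which holds by Lemma~\ref{refl}(a). \proofend

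\end{document}
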